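# Flat tori are not determined by their marked length spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 90$ we construct non-flat $C^\infty$ Riemannian metrics on $\mathbb R^n/\mathbb Z^n$ for which the shortest closed curve in each class $k\in\mathbb Z^n$ has length exactly $|k|$. Thus neither the marked length spectrum nor the stable norm characterizes flat tori. In fact, every closed manifold of dimension at least $90$ has a smooth metric with Euclidean stable norm. The same method answers negatively Mather's question on the differentiability of stable norms of $C^\infty$ metrics.

## 1. Introduction

Let $M$ be a closed connected manifold, and identify $H_1(M;\mathbb Z)/\text{torsion}$ with $\mathbb Z^b$. For a Riemannian metric $g$, let $\ell_g(k)$ be the least length of a closed curve in the class $k$. On a torus, $\ell_g$ is the *marked length spectrum*. The limit $\|k\|_g=\lim_{r\to\infty}\ell_g(rk)/r$ extends to the *stable norm* on $\mathbb R^b$. Two basic questions are which norms arise, and whether a Euclidean stable norm forces a torus to be flat.

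### Previous results

Extending an example of Hedlund [H], Babenko and Balacheff [BB] showed that in dimension at least three every centrally symmetric polytope with nonempty interior and rational vertex directions is a stable unit ball; see also [J].

Suppose that a metric on $T^n$ has the stable norm of a flat metric. It is known to be flat in three cases:

- if $n=2$ (Bangert [Ba]);
- if the two volumes are equal (Burago and Ivanov [BI]);
- if it is close to the flat metric in the smooth topology (Marques, Neves and Sun [MNS]).

The introduction of [MNS] records the global question as open for $n>2$, both for the stable norm and under the stronger hypothesis of equal marked length spectra. The non-rigidity examples of [MNS] and [N] concern a different invariant, the stable norm on $H_{n-1}$.

Burago, Ivanov and Kleiner [BIK] constructed stable norms that are not differentiable in irrational directions. Their metrics are $C^r$, in a dimension depending on $r$. Mather [Ma] asked whether, for a $C^\infty$ metric, the stable norm restricted to the smallest rational subspace containing a class $v\neq0$ is always differentiable at $v$.

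### New results

**Theorem A.** *For every $n\ge90$ there are non-flat $C^\infty$ metrics on $T^n$, of arbitrarily large volume, with the same marked length spectrum as the flat torus $\mathbb R^n/\mathbb Z^n$. For $n\ge93$ the same holds for every flat torus with rational Gram matrix, hence for a dense set of flat tori.*

This follows from a realization theorem on arbitrary manifolds.

**Theorem B.** *Suppose $\dim M\ge90$ and $b\ge1$. There is a $C^\infty$ metric $g$ on $M$ with $\ell_g(k)=|k|$ for all $k\in\mathbb Z^b$. In particular, its stable unit ball is the round ball. Moreover, there is a nonempty open set such that every metric $g'\ge g$ equal to $g$ outside that set has $\ell_{g'}=\ell_g$.*

There is no restriction on $b$ in terms of $\dim M$.

**Theorem C.** *Suppose $\dim M\ge90$ and $b\ge2$. There are a $C^\infty$ metric $g$ on $M$ and a class $v=(1,\omega,0,\dots,0)$, with $\omega$ irrational, such that*
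$$\|v+(0,s,0,\dots,0)\|_g\ge\|v\|_g+|s|\qquad(s\in\mathbb R).$$
*Thus Mather's question has a negative answer.*

The number $90$ has not been optimized. We do not decide the rigidity question for $3\le n<90$.

### The method

By Lagrange's theorem, each $k\in\mathbb Z^b$ has the length of some $a\in\mathbb Z^4$. We build a system of tubes in which a curve collects homology $k$ while travelling a vector $a$ in a flat four-dimensional factor. The other coordinates are the memory of a stack machine that certifies $|k|\le|a|$.

The certificate has infinitely many levels. An error at level $j$ saves length $O(B^{-j})$, for a large integer $B$. Each level needs only $O_b(B^{13})$ states, with an exponent independent of $b$. We store the levels as the disks of a Tower of Hanoi. Then the machine consists of finitely many affine maps, so the metric is smooth, and an error at any level costs more than it saves.

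Confining short curves to tubes is the idea of [H, BB]. The affine encoding of stacks follows Moore [Mo]. Keeping level $j$ within depth $O(j)$ of the top of the memory is inspired by the real-time counters of Seiferas and Vitányi [SV].

Throughout, $|\cdot|$ is the Euclidean norm, and integer parts of vectors are taken coordinatewise.

## 2. From chains to metrics

Let $m=\dim M\ge90$. Suppose we are given a finite set of *letters*, partitioned into *types*. Each letter $e$ comes with:

- a class $k(e)\in\mathbb Z^b$;
- a vector $a(e)=(a^0(e),a'(e))\in\mathbb Z\times\mathbb Z^3$ with $a^0(e)\ge1$;
- an affine automorphism $F_e$ of $\mathbb R^{84}$;
- a nonempty bounded open box $X_e\subset\mathbb R^{84}$ and a compact set $X'_e\subset X_e$.

Put $Y=(-R,R)^3$, where $R=3+\max_e|a(e)|$. For $y\in\mathbb R^3$ write $\hat y=(0,y)\in\mathbb R^4$.

A *chain* is a sequence $(e_t,x_t,y_t)$ with all letters of one type, $x_t\in X_{e_t}$ and $y_t\in Y$. The link from $t$ to $t+1$ has *length* and *energy*
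$$L_t=|a(e_t)+\hat y_{t+1}-\hat y_t|,\qquad E_t=|x_{t+1}-F_{e_t}x_t|^2 .$$
The chain is *exact* if $E_t=0$, $x_t\in X'_{e_t}$ and $|y_t|_\infty\le2$ for all $t$. For a periodic chain, sums are taken over a period.

**Proposition 2.1.** *Let $\|\cdot\|$ be a norm on $\mathbb R^b$. Suppose that, for some $C_0$, every periodic chain satisfies*
$$\Big\|\sum k(e_t)\Big\|\le\sum L_t+C_0\sum E_t. \tag{1}$$
*Then there are a smooth metric on $M$ and a compact set $\mathcal K\ne M$ such that:*

1. *Every closed curve $\Gamma$ has length at least $\|[\Gamma]\|$.*
2. *Every periodic exact chain gives a closed curve in $\mathcal K$ of class $\sum k(e_t)$ and length $\sum L_t$.*
3. *Every finite exact chain gives a closed curve of class $\sum k(e_t)+O(1)$ and length $\sum L_t+O(1)$.*

**Proof.** *Step 1: the tubes.* Choose disjoint closed intervals $I_e\subset(0,1)$, and put
$$\Xi_e=X_e\times\operatorname{int}I_e\times(0,1)\times(-1,1)^{m-90}\subset\mathbb R^{m-4}.$$
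Let $G_e$ be the product of $F_e$, an affine bijection $I_e\to[0,1]$, an affine bijection $[0,1]\to I_e$, and the identity. The sets $\Xi_e$ have disjoint closures, and so do the sets $G_e\Xi_e$. Choose a loop $\Gamma_e$ in $M$ of class $k(e)$. Choose the direction of the bijection $[0,1]\to I_e$ so that $G_e$ preserves orientation exactly when $\Gamma_e$ does.

Use coordinates $(\tau,y,\xi)\in\mathbb R\times\mathbb R^3\times\mathbb R^{m-4}$. For each type, let $O$ be the union of a body $(-\frac14,\frac14)\times W$ and, for each letter $e$ of that type, an outgoing and an incoming arm:
$$(0,\tfrac12]\times Y\times\Xi_e,\qquad [\tfrac12-a^0(e),0)\times(Y-a'(e))\times G_e\Xi_e .$$
Here $W$ is an open ball containing the closures of all the cross-sections. Glue the end *faces* of these two arms by
$$(\tau,y,\xi)\mapsto(\tau-a^0(e),\,y-a'(e),\,G_e\xi).$$
The result is the interior of a ball with one-handles attached. Let $U$ be the disjoint union of these manifolds over all types.

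Embed $U$ as a proper open subset of $M$ so that the loop through the handle $e$ is homotopic to $\Gamma_e$. To do so, embed the balls, join the attaching regions by disjoint arcs in the prescribed classes, and thicken the arcs. Since $m\ge3$, the only obstruction is orientation, which we have arranged.

Let $h=|d\xi|^2$ on $O$, except that on each incoming arm, outside the body, we interpolate in $\tau$ to $|d(G_e^{-1}\xi)|^2$ near the face. For $\kappa>0$,
$$g_\kappa=d\tau^2+|dy|^2+\kappa h$$
is a smooth metric on $U$.

*Step 2: closed curves in $U$.* Let $\Lambda$ bound $L_t+C_0E_t$ over all possible links. We show that for large $\kappa$ every closed curve $\Gamma$ in $U$ has length at least $\|[\Gamma]\|$.

We may assume that $\Gamma$ is transverse to the faces. Its crossings spell a cyclic word in the symbols $e^{\pm1}$, and $[\Gamma]$ is the corresponding sum of the $\pm k(e)$. Cancel adjacent inverse pairs until the word is cyclically reduced. If nothing survives, then $[\Gamma]=0$.

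Otherwise, let the surviving crossings have letters $e_t$ and coordinates $(\frac12,y_t,\xi_t)$ on the outgoing faces. Let $x_t\in X_{e_t}$ consist of the first $84$ coordinates of $\xi_t$. Let $l_t$ be the length of the arc from crossing $t$ to crossing $t+1$. Call this arc *short* if $l_t\le\Lambda$, and *long* otherwise.

Develop a short arc into $\mathbb R^m$ by continuing the chart $O$ across the faces. Its interior crossings cancel, so the development ends in the chart $O$ again. A passage between distinct faces of $O$ has length at least $\frac12$. Hence the reduced word of the crossings made so far always has length at most $2\Lambda+1$, and only finitely many changes of coordinates can occur. It follows that
$$l_t^2\ge|\Delta(\tau,y)|^2+c_1\kappa|\Delta\xi|^2, \tag{2}$$
where $c_1>0$ is independent of $\kappa$ and of the arc, and $\Delta$ is the difference of the endpoints in $O$.

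If the two crossings have opposite signs, the endpoints lie on distinct outgoing faces or on distinct incoming faces. Then $|\Delta\xi|$ is bounded below, which contradicts (2) for large $\kappa$. If both signs are positive, (2) gives $l_t^2\ge L_t^2+c_1\kappa E_t$. For large $\kappa$ we get
$$l_t\ge L_t+\frac{c_1\kappa}{2\Lambda}E_t\ge L_t+C_0E_t .$$
If both signs are negative, the same holds for the reversed arc.

If all arcs are short, (1) now proves the claim. Otherwise the long arcs divide the crossings into strings of constant sign. Close each string into a periodic chain by one extra link, reversing the string if necessary. The extra link contributes at most $\Lambda$ to the right side of (1), which is less than the length of the next long arc. Summing (1) over the strings proves the claim. Fix such a $\kappa$.

*Step 3: exact chains.* The two interval coordinates form a horseshoe. By nested intervals, every two-sided sequence of letters has an orbit whose interval coordinates at time $t$ lie in $I_{e_t}\times I_{e_{t-1}}$. This orbit is periodic if the sequence is. Set the last $m-90$ coordinates equal to zero. An exact chain thus gives points $\xi_t$, in fixed compact subsets of the $\Xi_{e_t}$, with $\xi_{t+1}=G_{e_t}\xi_t$.

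The straight segment from $(\frac12-a^0(e_t),\,y_t-a'(e_t),\,\xi_{t+1})$ to $(\frac12,y_{t+1},\xi_{t+1})$ lies in $O$, by the choice of $R$, and has length $L_t$. All such segments lie in one compact set $\mathcal K\subset U$. Concatenating them gives the curves in statements 2 and 3. In the finite case we close up by a path of bounded length.

*Step 4: extension to $M$.* Choose compact sets with $\mathcal K\subset\operatorname{int}\mathcal K_1$, $\mathcal K_1\subset\operatorname{int}\mathcal K_2$ and $\mathcal K_2\subset U$. Let $g_1$ be a smooth metric on $M$ equal to $g_\kappa$ on $\mathcal K_2$. Put $g=\phi^2g_1$, where $\phi\ge1$ is smooth, equals $1$ on $\mathcal K$, and equals a large constant $\phi_0$ outside $\mathcal K_1$.

Let $\Omega$ be a closed $\mathbb R^b$-valued one-form whose periods are the homology classes. An arc in $\mathcal K_2$ can be closed up in $U$ by a path of bounded length, staying in a fixed compact set. By Step 2 it satisfies $\|\int\Omega\|\le\operatorname{length}_g+C$, with $C$ independent of $\phi$.

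For large $\phi_0$, every arc outside $\mathcal K_1$ satisfies $\|\int\Omega\|\le\frac12\operatorname{length}_g$, and every excursion from $\mathcal K_1$ that leaves $\mathcal K_2$ has length at least $2C$. Statement 1 follows for curves contained in $\mathcal K_2$ or disjoint from $\mathcal K_1$. Any other closed curve alternates between such excursions and arcs in $\mathcal K_2$, and we add the inequalities. ∎

## 3. The stack machine

### 3.1. Automata

Let $B=300N^2$, with $N$ a positive integer. An *automaton* has a finite set $Z$ of states, a finite set $\mathcal M$ of messages containing an element $0$, and a set of allowed transitions. Each state has a *counter* in $\mathbb Z/B$. A transition reads a message and increases the counter by one. It outputs a message exactly when the new counter is $0$. For a given state and input there may be several transitions, or none. We also let the automaton read the empty input $\varnothing\notin\mathcal M$ without changing state, and we write $\varnothing$ for the absence of output. We assume
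$$2|Z|+1\le N^{27},\qquad 2|\mathcal M|+3\le N^3. \tag{3}$$

We are also given a finite set of *ticks*. Each has a type, vectors $k\in\mathbb Z^b$ and $a\in\mathbb Z^4$ with $a^0\ge1$, and a message in $\mathcal M$.

The machine will simulate a cascade of copies of the automaton. Copy $0$ reads the messages of the ticks, and copy $j+1$ reads the output of copy $j$.

### 3.2. Letters

There are four stacks: three *pegs*, indexed by $\mathbb Z/3$, and a *call stack*. A symbol on a peg, called a *disk*, is either a pair $(z,\nu)\in Z\times\{0,1\}$ or the terminal symbol $\bot$. A *call* is either a pair $(\delta,\mu)\in\{\pm1\}\times(\mathcal M\cup\{\varnothing\})$ or the idle symbol $*$.

*Round* $t$ has a tick and consists of the *steps* $2t+1$ and $2t+2$. The odd step obtains the call $(+1,\mu)$, where $\mu$ is the message of the tick. The even step obtains its call by popping the call stack.

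If step $s$ obtains $*$, it does nothing more. If it obtains $(\delta,\mu)$, it pops a disk from peg $s-\delta$ and pushes a disk onto peg $s+\delta$, according to these rules.

- If it pops $\bot$, we require $\mu\in\{0,\varnothing\}$. It pushes the disk $\bot$ and the call $*$.
- If it pops $(z,\nu)$, it makes a transition $z\to z'$ with input $\mu$ and output $\mu'$, and pushes the disk $(z',1-\nu)$. If $\nu=1$, it also pushes the call $(-\delta,\mu')$. If $\nu=0$, we require $\mu'=\varnothing$, and it pushes no call.

A *letter* is a tick together with a record of two steps obeying these rules, including all symbols popped and pushed. It inherits its type, $k$ and $a$ from the tick. During round $t$ we refer to peg $i$ by the relative name $i-2t$, so the set of letters does not depend on $t$.

We next define the affine maps. Write $\mathbb R^{84}=(\mathbb R^{27})^3\times\mathbb R^3$, with one factor for each stack, and put $\rho=1/(12N)$. By (3), we can assign to the symbols $\omega$ of each stack distinct points $\zeta_\omega\in3\rho\{0,\dots,N-1\}^d$, where $d=27$ or $3$. Pushing $\omega$ acts on its factor by $x\mapsto\zeta_\omega+\rho x$. Popping $\omega$ acts by the inverse map.

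Let $F_e$ be the composition of the operations in $e$, followed by the renaming of the pegs for the next round. Let $X_e$ be the open box of points that start in $(-1,1)^{84}$ and remain there after each operation. Define $X_e'$ in the same way using $[0,\frac12]^{84}$. Discard the letters with $X_e$ empty. We now have the data of Section 2.

### 3.3. Faults

In a sequence of letters, nothing forces a popped symbol to agree with the symbol pushed earlier. On each stack, match pushes with pops as one matches brackets. A matched pair has *order at most $j$* if its steps differ by at most $2^{j+1}$ and the brackets inside it are nested to depth at most $j$. A *fault* is a matched pair with different symbols.

**Lemma 3.1.** *If a chain has a fault of order at most $j$, then the sum of $E_t$ over the rounds spanned by the fault is at least $2^{-j}\rho^{2j+2}$.*

**Proof.** Passing to an innermost fault on the same stack, we may assume that the pairs inside it are not faults. Let $\omega\ne\omega'$ be its symbols. Let $x$ and $x'$ be the coordinates of that stack just before the push and just after the pop. The inner operations cancel, so
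$$x'-x=\rho^{-1}(\zeta_\omega-\zeta_{\omega'})+\sum_t\rho^{-h_t}\eta_t .$$
Here $\eta_t$ is the relevant component of $x_{t+1}-F_{e_t}x_t$, we have $1\le h_t\le j+1$, and there are at most $2^j$ terms. In the sup norm, the left side is less than $2$ and the first term on the right is at least $3$. Hence $\sum|\eta_t|\ge\rho^{j+1}$. Apply the Cauchy–Schwarz inequality. ∎

Without faults of low order, the machine follows the Tower of Hanoi schedule, whatever its initial contents.

**Lemma 3.2.** *Suppose the steps $[s_1,s_2]$ contain no fault of order at most $j$. There are $j_*\in\{0,\dots,j\}$ and an even integer $\theta$ with the following properties. For $0\le i\le j_*$ put*
$$S_i=\{s:\ s_1+2^i-1\le s\le s_2,\quad s\equiv\theta+2^i\pmod{2^{i+1}}\}.$$

*(a) Each $s\in S_i$ obtains a call with $\delta=(-1)^i$. For $i\ge1$, this pop is matched with a push of the same call at step $s-2^{i-1}\in S_{i-1}$.*

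*(b) If $s,s+2^{i+1}\in S_i$, the disk push at $s$ is matched with the disk pop at $s+2^{i+1}$, and their symbols agree.*

*(c) If $i<j_*$, the disk moved on $S_i$ is not $\bot$, and $s\in S_i$ pushes a call exactly when $s\equiv\theta+2^i\pmod{2^{i+2}}$. If $j_*<j$, the disk moved on $S_{j_*}$ is $\bot$.*

**Proof.** We use induction on $i$. At stage $i$, the residue of $\theta$ modulo $2^{i+1}$ is fixed, (a) is known for $i$, and (a)–(c) are known for all $l<i$. The rule for odd steps starts the induction.

To prove (b), put $s^\circ=s+2^i$ and $s'=s+2^{i+1}$. Since $(-1)^i\equiv2^i\pmod3$, step $s$ pushes onto peg $s^\circ$ and step $s'$ pops from it. Step $s^\circ$ does not touch this peg.

Every other step $u\in(s,s')$ belongs to some $S_l$ with $l<i$. It pops from peg $u-2^l$ and pushes onto peg $u+2^l$. By induction these operations are matched with steps $u-2^{l+1}$ and $u+2^{l+1}$, whenever those lie in $(s,s')$. If $u\pm2^{l+1}$ lies outside $(s,s')$, then $u\pm2^l\in\{s,s'\}$, so the peg concerned is not $s^\circ$. Thus the intermediate operations on peg $s^\circ$ are matched among themselves, with at most one open pair for each $l<i$. The operations at $s$ and $s'$ therefore form a matched pair of order at most $i$, and their symbols agree. This proves (b).

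If $i=j$, or if the disk on $S_i$ is $\bot$, stop with $j_*=i$. Otherwise its bit $\nu$ alternates. Choose $\theta$ modulo $2^{i+2}$ so that (c) holds.

Now let $s\in S_i$ push a call, with $s+2^i\le s_2$. Each $u\in(s,s+2^i)$ belongs to some $S_l$ with $l<i$. If $u$ pops a call, the matching push is at $u-2^{l-1}>s$. If $u$ pushes a call, the matching pop is at $u+2^l\le s+2^i$. Equality is impossible, because modulo $2^{l+2}$ we have $u+2^l\equiv\theta+2^{l+1}$ and $s+2^i\equiv\theta$. So the intermediate call operations are matched among themselves, to depth at most $i$. The even step $s+2^i$ therefore pops the call pushed at $s$, and this pair has order at most $i$. This proves (a) for $i+1$. ∎

### 3.4. Marks and blocks

Fix a two-sided sequence of letters. Call $t$ a *$j$-mark* if each step $2t+2^i$, $0\le i<j$, pushes a call carrying a message in $\mathcal M$. Every $t$ is a $0$-mark, and a $(j+1)$-mark is a $j$-mark.

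Let $\mu_0(t)$ be the message of tick $t$. At a $(j+1)$-mark, let $\mu_{j+1}(t)$ and $z_j(t)$ be the message and the state pushed at step $2t+2^j$.

Call $[t,t']$ *$j$-clean* if the steps $[2t+1,2t'+2^j]$ contain no fault of order at most $j$.

**Lemma 3.3.** *Let $[t,t']$ be $j$-clean and contain an $i$-mark, where $i\le j$. Then its $i$-marks are exactly its elements in one residue class modulo $B^i$, and one of the following holds.*

*(T) All these marks have $\mu_i=0$, and none is an $(i+1)$-mark.*

*(R) There is a run of the automaton reading their messages $\mu_i(u)$ in order. It produces output exactly at the $(i+1)$-marks $u$. There the output is $\mu_{i+1}(u)$ and the new state is $z_i(u)$.*

**Proof.** Apply Lemma 3.2. We show by induction on $l\le i$ that $l\le j_*$, and that $u\in[t,t']$ is an $l$-mark exactly when step $2u+2^l$ lies in $S_l$ and obtains a nonempty message, which is then $\mu_l(u)$. This is clear for $l=0$.

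Given the assertion for $l$, part (b) yields (T) at level $l$ if the disk is $\bot$, and (R) otherwise. If $l<i$, there is an $(l+1)$-mark, so (R) holds and $j_*>l$. A nonempty output requires a nonempty input and is always pushed in a call. So (c) and (a) give the assertion for $l+1$. Finally, the counter shows that exactly every $B$-th $l$-mark is an $(l+1)$-mark. ∎

A *$0$-block* is a single round $(t,t+1]$. For $j\ge1$, a *$j$-block* is an interval of rounds $(t,t']$ such that $t'=t+B^j$, both $t$ and $t'$ are $j$-marks, and $[t,t']$ is $j$-clean. The *level* of a $j$-block $(t,t']$ is $j$, and its *message* is $\mu_j(t')$.

Lemma 3.3 has two consequences.

- A $(j+1)$-block $(t,t']$ is a union of $B$ consecutive $j$-blocks. Reading their messages, the automaton can pass from $z_j(t)$ to $z_j(t')$ and output the message of the large block.
- Overlapping $j$-blocks coincide. Hence any two blocks are nested or disjoint.

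For a periodic chain, the translate of a block by a period is a block. So no block is longer than the period, and the maximal blocks form a periodic partition of the rounds. Call a maximal block *bad* if its message is nonzero or if it is adjacent to a maximal block of higher level.

**Proposition 3.4.** *There is a constant $C$ such that every periodic chain satisfies*
$$\sum_{T\text{ bad}}B^{-\operatorname{level}(T)}\le C\sum E_t .$$

**Proof.** Let $T=(t,t']$ be a maximal $j$-block, and suppose that $[t-B^{j+1},t'+B^{j+1}]$ is $(j+1)$-clean. Apply Lemma 3.3 with $i=j$. In case (R), $T$ lies in a $(j+1)$-block, contrary to maximality. In case (T), its message is zero and its endpoints are not $(j+1)$-marks, so it is not bad.

Thus each bad $j$-block has a fault of order at most $j+1$ within $2B^{j+1}$ rounds of it. A given round is that close to at most $5B$ blocks of level $j$. By Lemma 3.1, the number of bad $j$-blocks per period is at most $5B\,2^{j+1}\rho^{-2j-4}\sum E_t$. Multiply by $B^{-j}$ and sum over $j$. The series converges because $2/(\rho^2B)=288/300<1$. ∎

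### 3.5. Running the machine

**Lemma 3.5.** *Let $0\le J\le\infty$. Suppose we are given ticks of one type, indexed by $\mathbb Z$, and messages $\mu_j(t)$ for all finite $j\le J$ and $t\in B^j\mathbb Z$, where $\mu_0$ gives the messages of the ticks. Suppose that for each $j<J$ a run of the automaton reads the $\mu_j(t)$ in order and outputs $\mu_{j+1}(t)$ at each $t\in B^{j+1}\mathbb Z$. If $J<\infty$, suppose also that $\mu_J=0$ and that the ticks and runs have period $B^J$.*

*Then there are letters $e_t$ with these ticks and points $x_t\in X'_{e_t}$ with $x_{t+1}=F_{e_t}x_t$. If $J<\infty$ they have period $B^J$. If $J=\infty$ they exist on every finite interval of positive $t$.*

**Proof.** Let the steps of $2$-adic valuation $i\le J$ move "disk $i$", with $\delta=(-1)^i$. For $i<J$, this disk holds the state of the $i$-th run, and is popped with $\nu=1$ at the steps $s\equiv2^i\pmod{2^{i+2}}$. If $J<\infty$, disk $J$ is $\bot$, and the steps divisible by $2^{J+1}$ obtain $*$.

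Disk $i$ reads $\mu_i(t)$ at step $2t+2^i$ for $t\in B^i\mathbb Z$, and reads $\varnothing$ at its other steps. Since $B$ is even, step $2t+2^i$ has valuation $i$. If $i<J$ and $B^{i+1}$ divides $t$, it has $\nu=1$. So the rules are obeyed. For finite $J$, the letters have period $B^J$, since $2^{J+1}$ divides $2B^J$.

The matching arguments in Lemma 3.2 use only this pattern of pushes and pops. They show that a push of disk $i$ is matched with its next pop, and that a call pushed by disk $i$ is popped $2^i$ steps later. Hence there are no faults.

In the periodic case, the content of a stack is its finite list of pushed symbols not yet popped. In the case $J=\infty$, start the stacks with the symbols required by the unmatched pops. Encode a content $\omega_0\omega_1\cdots$, read from the top, by $\sum_i\rho^i\zeta_{\omega_i}\in[0,\frac12]^d$. This gives the points $x_t$. ∎

## 4. Euclidean lengths

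### 4.1. The automaton

Let $\sigma(k)$ be the sum of the coordinates of $k\in\mathbb Z^b$. Write elements of $\mathbb Z^5$ as $\varepsilon=(\varepsilon^a,\varepsilon^\sigma)\in\mathbb Z^4\times\mathbb Z$, and put
$$\begin{aligned}\Phi(\varepsilon_0,\dots,\varepsilon_{B-1})&=\sum_{i<l}\big(|\varepsilon_i^a-\varepsilon_l^a|^2-\varepsilon_i^\sigma+\varepsilon_l^\sigma\big)\\&=\sum_i\big(B|\varepsilon_i^a|^2+(2i-B+1)\varepsilon_i^\sigma\big)-\Big|\sum_i\varepsilon_i^a\Big|^2 .\end{aligned}$$
This is unchanged when the same vector is added to every argument.

Let $k_i\in\mathbb Z^b$ and $a_i\in\mathbb Z^4$ for $0\le i<B$, and suppose $(a_i,\sigma(k_i))=V+\varepsilon_i$ with $V$ independent of $i$. Then
$$\Big|\sum k_i\Big|^2-\Big|\sum a_i\Big|^2\le B\sum\big(|k_i|^2-|a_i|^2\big)+\Phi(\varepsilon_0,\dots,\varepsilon_{B-1}). \tag{4}$$
Indeed, apply the identity $|\sum u_i|^2=B\sum|u_i|^2-\sum_{i<l}|u_i-u_l|^2$ to both families, and use $|u|^2\ge\sigma(u)$ for integer vectors $u$. Equality holds if $k_i-k_l\in\{0,1\}^b$ for all $i<l$. The correction $\Phi$ involves only five coordinates, whatever $b$ is.

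Let $c$ be a constant depending only on $b$, to be fixed in §4.3.

**Messages** are pairs $(\varepsilon,\gamma)\in\mathbb Z^5\times\mathbb Z$ with $|\varepsilon|\le c$ and $|\gamma|\le cB$.

**States** are tuples $(i,d,r,\alpha)$. Here $i\in\{0,\dots,B-1\}$ is the counter, $d\in\{0,\dots,B-1\}^5$, $r\in\mathbb Z^5$ with $|r|\le cB$, and $\alpha\in\mathbb Z$ with $|\alpha|\le cB^2$.

**Transitions.** On reading $(\varepsilon,\gamma)$, form
$$\tilde r=r+\varepsilon,\qquad\tilde\alpha=\alpha+B\gamma+B|\varepsilon^a|^2+(2i-B+1)\varepsilon^\sigma .$$
If $i<B-1$, the new state is $(i+1,d,\tilde r,\tilde\alpha)$. If $i=B-1$, choose an integer $\gamma^*$, output $(\tilde r-d,\gamma^*)$, and pass to $(0,d,0,\tilde\alpha-|\tilde r^a|^2-\gamma^*)$. A transition is allowed when its new state and its output satisfy the stated bounds.

Thus a full cycle from $(0,d,0,\alpha)$ to $(0,d,0,\alpha')$, with inputs $(\varepsilon_i,\gamma_i)$ and output $(\varepsilon,\gamma)$, is described, apart from the bounds, by
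$$\sum\varepsilon_i=d+\varepsilon,\qquad B\sum\gamma_i+\Phi(\varepsilon_0,\dots,\varepsilon_{B-1})=\alpha'-\alpha+\gamma. \tag{5}$$

**Ticks** are triples $(V,k,a)\in\mathbb Z^5\times\mathbb Z^b\times\mathbb Z^4$ with $|V|,|k|,|a|\le cB$ and $a^0\ge1$, such that
$$\big((a,\sigma(k))-V,\ |k|^2-|a|^2\big)$$
is a message. This is the message of the tick, and $V$ is its type.

We have $|Z|=O_b(B^{13})=O_b(N^{26})$ and $|\mathcal M|=O_b(N^2)$. So (3) holds for large $N$. Fix such an $N$.

### 4.2. The lower bound

Consider a periodic chain of type $V$. At a $j$-mark $t$, write $z_i(t)=(0,d_i(t),0,\alpha_i(t))$ for $i<j$, and put
$$v_j(t)=V+\sum_{i<j}B^{-i-1}d_i(t),\qquad A_j(t)=\sum_{i<j}B^{-i-1}\alpha_i(t).$$
For a block $T$, let $k_T$ and $a_T$ be the sums of $k$ and $a$ over its rounds.

**Lemma 4.1.** *If $T=(t,t']$ is a $j$-block with message $(\varepsilon,\gamma)$, then $v_j(t)=v_j(t')$ and*
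$$(a_T,\sigma(k_T))=B^jv_j(t)+\varepsilon,\qquad |k_T|^2-|a_T|^2\le B^j\big(A_j(t')-A_j(t)\big)+\gamma .$$

**Proof.** For $j=0$ this is the definition of a tick. Suppose it holds for the $B$ sub-blocks of a $(j+1)$-block. They have a common value of $v_j$. The digit $d_j$ is preserved, so $v_{j+1}(t)=v_{j+1}(t')$. The first equation of (5) gives the asserted identity. By (4), and telescoping,
$$|k_T|^2-|a_T|^2\le B^{j+1}\big(A_j(t')-A_j(t)\big)+B\sum\gamma_i+\Phi(\varepsilon_0,\dots,\varepsilon_{B-1}).$$
The second equation of (5) completes the induction. ∎

We now prove (1) for the Euclidean norm. Constants in this argument may depend on $B$, but not on the chain.

For a maximal $j$-block $T=(t,t']$, put $u_T=B^{-j}a_T$. Then $1\le|u_T|\le cB$. We have
$$|k_T|\le|a_T|+\frac{|k_T|^2-|a_T|^2}{2|a_T|},\qquad\sum_{s\in T}L_s\ge|a_T|+\frac{u_T}{|u_T|}\cdot(\hat y_{t'+1}-\hat y_{t+1}).$$
Set $\Psi(u,A,y)=(A/2-u\cdot\hat y)/|u|$. Lemma 4.1 gives
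$$|k_T|-\sum_{s\in T}L_s\le\Psi\big(u_T,A_j(t'),y_{t'+1}\big)-\Psi\big(u_T,A_j(t),y_{t+1}\big)+B^{-j}|\gamma|. \tag{6}$$
The arguments of $\Psi$ are uniformly bounded and $|u_T|\ge1$, so $\Psi$ is Lipschitz on their range.

Sum (6) over a period. At the common endpoint $t$ of two maximal blocks, of levels $j$ and $j'$, the two values of $\Psi$ have opposite signs and the same $y$. The quantity
$$|v_j(t)-v_{j'}(t)|+|A_j(t)-A_{j'}(t)|$$
vanishes if $j=j'$. Otherwise it is $O(B^{-\min(j,j')})$, and the block of lower level is bad. Also $u_T=v_j(t)^a+B^{-j}\varepsilon^a$. The remaining errors $B^{-j}|\varepsilon|$ and $B^{-j}|\gamma|$ are $O(B^{-j})$, and vanish unless $T$ is bad. Therefore
$$\Big|\sum k(e_t)\Big|\le\sum_T|k_T|\le\sum L_t+C\sum_{T\text{ bad}}B^{-\operatorname{level}(T)} .$$
Proposition 3.4 gives (1).

### 4.3. An exact chain in every class

Fix $k\in\mathbb Z^b\setminus\{0\}$. We construct a periodic exact chain of class $k$ and length $|k|$. In this subsection, constants in $O(\cdot)$ depend only on $b$, and not on $B$, $c$ or $k$.

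By the four-square theorem, choose $a\in\mathbb Z^4$ with $|a|=|k|$ and $a^0=|a|_\infty$. Then $a^0\ge|k|/2$. If $|k|<10\sqrt b\,B$, put $J=0$. Otherwise choose $J\ge1$ with $10\sqrt b\le B^{-J}|k|<10\sqrt b\,B$. Put $w=B^{-J}k$ and $v=B^{-J}a$, so that $|w|=|v|=O(B)$.

**Subdividing $k$.** For $j\le J$, a *$j$-cell* is an interval $(t,t+B^j]$ with $t\in B^j\mathbb Z$. Give each $J$-cell $T$ the vector $k_T=k$. Recursively distribute $k_T$ among the $B$ subcells of $T$ as follows. If a coordinate equals $Bq+r$ with $0\le r<B$, give $q+1$ to the first $r$ subcells and $q$ to the others.

Equality holds in (4) for each subdivision. Each coordinate in a subcell differs from $1/B$ times its parent's coordinate by at most $1-1/B$. By induction, every $j$-cell satisfies
$$|k_T-B^jw|_\infty\le1. \tag{7}$$

**Subdividing $a$.** Define $K_t\in\mathbb Z^b$ by $K_0=0$ and $K_t-K_{t-1}=k_{(t-1,t]}$. Put
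$$\lambda_t=\frac{K_t\cdot k}{|k|^2},\qquad P_t=\lfloor\lambda_ta\rfloor\in\mathbb Z^4 .$$
Then $P_{t+B^J}=P_t+a$. Write $\Delta_T$ for the increment across a cell $T$, and put $a_T=\Delta_TP$. By (7) and $|a|=|k|$,
$$|a_T-B^jv|\le\sqrt b+2. \tag{8}$$
Every $0$-cell has $a_T^0\ge1$. For $J\ge1$ this follows from (8) and $v^0\ge5\sqrt b$. For $J=0$ we have $a_T=a$.

The function
$$f(t)=2(w\cdot K_t-v\cdot P_t)=2v\cdot(\lambda_ta-P_t)$$
has period $B^J$ and is $O(B)$. Since $|w|=|v|$, every $j$-cell satisfies
$$|k_T|^2-|a_T|^2=B^j\Delta_Tf+|k_T-B^jw|^2-|a_T-B^jv|^2=B^j\Delta_Tf+O(1). \tag{9}$$

**The runs.** Put
$$V_j=\lfloor B^j(v,\sigma(w))\rfloor,\qquad n_0(t)=0,\qquad n_j(t)=\lfloor B^jf(t)\rfloor\quad(j\ge1).$$
Give a $0$-cell the tick $(V_0,k_T,a_T)$. Give a $j$-cell the message
$$\varepsilon_T=(a_T,\sigma(k_T))-V_j,\qquad\gamma_T=|k_T|^2-|a_T|^2-\Delta_Tn_j .$$
For $j=0$ this is the message of its tick, and for $j=J$ it is zero. For $j<J$, let the state of the $j$-th run at $t\in B^{j+1}\mathbb Z$ be
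$$\big(0,\ V_{j+1}-BV_j,\ 0,\ n_{j+1}(t)-Bn_j(t)\big).$$
The first equation of (5) is immediate. The second is the equality case of (4).

It remains to check the bounds.

- The entries of the ticks are $O(B)$, and $V_{j+1}-BV_j\in\{0,\dots,B-1\}^5$.
- By (7) and (8), $\varepsilon_T=O(1)$. So $r=O(B)$ throughout each cycle.
- By (9), $\gamma_T=O(1)$ for $j\ge1$, and $\gamma_T=\Delta_Tf+O(1)$ for $j=0$. In both cases a sum of at most $B$ consecutive $\gamma_T$ is $O(B)$.
- We have $n_{j+1}-Bn_j=O(B^2)$. With the preceding bounds, this gives $\alpha=O(B^2)$ throughout each cycle.

Take $c$ larger than all these implied constants. This choice depends only on $b$, as required in §4.1. Lemma 3.5 now gives letters $e_t$ and points $x_t$ of period $B^J$ with zero energy.

**The length.** Define $y_{t+1}$ by
$$\hat y_{t+1}=(P_t^0/a^0)\,a-P_t .$$
This sequence has period $B^J$. Since $|P_t^0/a^0-\lambda_t|\le1/a^0$ and $a^0=|a|_\infty$, we have $|y_{t+1}|_\infty\le2$. So the chain is exact. Moreover,
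$$a(e_t)+\hat y_{t+1}-\hat y_t=\frac{P_t^0-P_{t-1}^0}{a^0}\,a$$
is a positive multiple of $a$. Over a period we obtain $\sum L_t=|a|=|k|$ and $\sum k(e_t)=k$.

### 4.4. Proofs of Theorems B and A

**Theorem B.** By §4.2, Proposition 2.1 applies and gives a smooth metric with $\ell_g(k)\ge|k|$. By §4.3, for each $k\ne0$ equality is attained by a curve in $\mathcal K$. Increasing the metric on $M\setminus\mathcal K$ preserves both facts. ∎

**Theorem A.** Apply Theorem B to $T^n$. Increase the metric outside $\mathcal K$ so that on a small ball it is a large multiple of a round metric. The result is non-flat, its volume is as large as we wish, and its marked length spectrum is $k\mapsto|k|$.

Now let $\mathcal L\subset\mathbb R^n$ be a lattice with rational Gram matrix, where $n\ge93$. A positive definite rational quadratic form in at least four variables represents $1$ over $\mathbb Q$ [S, Chapter IV]. Taking successive orthogonal complements, we find orthonormal vectors $f_1,\dots,f_{90}\in\mathcal L\otimes\mathbb Q$. The orthogonal projection of $\mathcal L$ to their span lies in $q^{-1}\bigoplus\mathbb Zf_i$ for some integer $q$.

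On this span, take the lift of one of the metrics just constructed on $T^{90}$, rescaled to be periodic under $q^{-1}\bigoplus\mathbb Zf_i$. Form its product with the Euclidean metric on the orthogonal complement. The product is non-flat and $\mathcal L$-invariant. The squared minimal displacement of a translation $k\in\mathcal L$ is the sum of its squared minimal displacements in the two factors, which is $|k|^2$. So the quotient has the marked length spectrum of the flat torus $\mathbb R^n/\mathcal L$. Its volume is a fixed multiple of that of the metric on $T^{90}$. ∎

## 5. An irrational corner

We prove Theorem C with a second automaton. Work in $\mathbb Z^2\subset\mathbb Z^b$. Let $\beta>B$ be the positive root of $\beta^2=B\beta+1$, which is irrational. Put
$$Q=\begin{pmatrix}B&1\\1&0\end{pmatrix},\qquad v=(1,\beta^{-1}),\qquad\chi(k)=k_2-\beta^{-1}k_1 .$$
Then $Qv=\beta v$, $\chi(v)=0$ and $\chi\circ Q=-\beta^{-1}\chi$.

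The messages are the elements of $\{0,1\}^2$. The states are pairs $(i,\alpha)$, where $i$ is the counter and $\alpha\in\mathbb Z^2$ has $|\alpha|_\infty\le3B$. On reading $\varepsilon$, the automaton adds $\varepsilon$ to $\alpha$. When the counter returns to zero, it also outputs any message $\varepsilon^*$ and subtracts $Q\varepsilon^*$ from $\alpha$. The new state must satisfy the bound.

There is one type and there are two ticks, with $k=(1,0)$ and $k=(1,1)$. Each has $a=(1,0,0,0)$ and message $k$. Condition (3) holds for large $N$.

**The lower bound.** Let $\alpha_i(t)$ be the vector in the state $z_i(t)$. By induction, a $j$-block $T=(t,t']$ with message $\varepsilon$ satisfies
$$k_T=\sum_{i<j}Q^i\big(\alpha_i(t')-\alpha_i(t)\big)+Q^j\varepsilon .$$
With $A_j(t)=\sum_{i<j}(-\beta)^{-i}\chi(\alpha_i(t))$, this gives
$$\chi(k_T)=A_j(t')-A_j(t)+(-\beta)^{-j}\chi(\varepsilon).$$
Sum over the maximal blocks of a periodic chain of total class $k$. At a common endpoint of blocks of levels $j$ and $j'$, the boundary terms cancel if $j=j'$, and otherwise leave $O(\beta^{-\min(j,j')})$. Since $\beta>B$, Proposition 3.4 gives $|\chi(k)|\le C_0\sum E_t$. Also, $k_1$ equals the period, which is at most $\sum L_t$. So (1) holds for the norm
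$$\|k\|=|k_1|+|\chi(k)|+|k_3|+\dots+|k_b| .$$
Proposition 2.1 gives a smooth metric $g$ with $\|\cdot\|_g\ge\|\cdot\|$.

**Equality at $v$.** Put
$$n_j(t)=\lfloor t\beta^{-j}v\rfloor,\qquad\mu_j(t)=n_j(t)-n_j(t-B^j).$$
Then $\mu_j(t)\in\{0,1\}^2$, and $\mu_0(t)$ is the message of a tick. At $t\in B^{j+1}\mathbb Z$, let the $j$-th run have state $(0,\,n_j(t)-Qn_{j+1}(t))$. This vector has sup norm at most $B+1$, because $Qv=\beta v$. During a cycle its sup norm stays at most $2B+1$. These runs therefore satisfy Lemma 3.5 with $J=\infty$.

Taking $y_t=0$, we obtain, for every positive integer $p$, an exact chain of length $p$ and class $pv+O(1)$. Statement 3 of Proposition 2.1 gives $\|v\|_g\le1=\|v\|$. Hence $\|v\|_g=1$, and
$$\|v+(0,s,0,\dots,0)\|_g\ge\|v+(0,s,0,\dots,0)\|=1+|s| .$$
The smallest rational subspace containing $v$ is the plane of the first two coordinates, and the restriction of the stable norm to it is not differentiable at $v$. ∎
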